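\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\stage}[1]{\smallskip\noindent\textbf{#1}}

\title{On the Page Number of Upward Planar Graphs:\\ A Polylogarithmic Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many pages does an upward book embedding of an upward planar graph need? The question goes back to Nowakowski and Parker (1989), and the best known upper bound for graphs with $n$ vertices is $O(n^{2/3}\log^{2/3}n)$. We prove that $O(\log^4 n\log\log n)$ pages suffice. More precisely, every upward planar graph has a topological ordering, computable in expected polynomial time, in which every set of pairwise crossing edges has size $O(\log^4 n)$. In particular, planar posets have polylogarithmic page number. For $st$-plane graphs in which no internal face has a single edge as its left boundary, a class that contains the diagrams of planar lattices, we show that $O(\log n\log\log n)$ pages suffice.
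\end{abstract}

\section{Introduction}

Much of the theory of drawing directed acyclic graphs concerns \emph{upward} drawings, in which every edge climbs from its tail to its head. A digraph that has such a drawing without crossings is \emph{upward planar}. These digraphs are exactly the subgraphs of \emph{$st$-planar graphs}, the planar acyclic digraphs with one source~$s$ and one sink~$t$ that lie on a common face~\cite{DT88,Kelly87}. Reachability in an $st$-planar graph is captured by two topological orderings, the $x$- and $y$-orders of a \emph{dominance drawing}: a vertex reaches another exactly when it precedes it in both~\cite{DTT92}. Angelini et al.~\cite{ABD25} investigated when such a drawing can be planar and straight-line, and traced the difficulty to the interplay of left and right transitive edges. They later proved that it always can~\cite{ABD26}.

This paper asks how well a \emph{single} topological ordering $\prec$ can represent an upward planar graph. Two edges $(a,b)$ and $(c,d)$ with $a\prec c$ \emph{cross} if $c\prec b\prec d$. An \emph{upward book embedding} consists of a topological ordering and a partition of the edges into \emph{pages}, none of which contains two crossing edges. The \emph{page number}, or \emph{stack number}, is the least number of pages in such an embedding. A \emph{twist} is a set of pairwise crossing edges; its members need distinct pages.

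Undirected planar graphs, for which any vertex ordering is allowed, need at most four pages~\cite{Yan89}, whereas planar acyclic digraphs can need linearly many~\cite{HPT99}. Nowakowski and Parker~\cite{NP89} raised the problem of bounding the page number of posets with a planar diagram, and its extension to upward planar graphs became a central problem on linear layouts. Constant bounds are known for directed trees~\cite{HPT99,NP89}, series-parallel digraphs~\cite{AR96,DDLW06}, upward planar $3$-trees~\cite{FFR13}, and outerplanar acyclic digraphs~\cite{JMU25}. For general upward planar graphs, even a sublinear bound was missing until Jungeblut, Merker, and Ueckerdt~\cite{JMU23} proved the bound $O(n^{2/3}\log^{2/3}n)$. Their paper also contains the largest published lower bound, which is~$5$.

The upper bound of~\cite{JMU23} covers the long directed paths by few paths and handles the remaining edges with the $x$-order of a dominance drawing. Neither ingredient does well on graphs that are both tall and wide. For example, the two dominance orders list a $\sqrt n\times\sqrt n$ grid by rows and by columns, and each has twists of size $\sqrt n$. We show that a suitable mixture of the two orders always has small twists.

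\begin{theorem}\label{th:main}
Every $n$-vertex upward planar graph has a topological ordering in which every twist has size $O(\log^4 n)$, and such an ordering can be computed in expected polynomial time. Hence, its page number is $O(\log^4 n\log\log n)$.
\end{theorem}

We scan the graph from left to right and place each new group of vertices either right after its lower neighbor or right before its upper neighbor. Making the same choice throughout produces one of the two dominance orders. Any set of choices gives every vertex a \emph{lineage}, which leads back through the vertices next to which it was placed, and a \emph{track}, which leads forward through the edges that later pass over it. Section~\ref{se:preliminaries} sets this up and shows that a large twist forces some lineage to touch some track many times. The rest of the paper is organized as follows.

\begin{itemize}
\item In Section~\ref{se:non-transitive}, we treat the \emph{left-non-transitive} $st$-plane graphs of~\cite{ABD25}. For them a simple deterministic rule gives twists of size $O(\log n)$. This covers planar lattices, about which Nowakowski and Parker also asked.
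\item In Section~\ref{se:normal}, we turn to arbitrary upward planar graphs. We use dummy vertices to make the scan \emph{normal}, which limits how vertices of large degree can interact.
\item In Section~\ref{se:random}, we interpolate between the two dominance orders by a random monotone sequence of $O(\log n)$ sets of choices. We prove that a lineage and a track taken from \emph{different} members of the sequence touch only $O(\log^3 n)$ times, unless they cross.
\item In Section~\ref{se:combining}, we merge the members of the sequence into one set of choices. Each lineage and each track switches between members only $O(\log n)$ times, and a lineage and a track that touch always follow different members. This proves Theorem~\ref{th:main}.
\end{itemize}

Bounding twists instead of pages follows~\cite{FFR13,JMU23}. The face-by-face scan is the ear decomposition used for dominance drawings in~\cite{ABD25}. Lineages and tracks resemble the dual families of coalescing random walks of T\'oth and Werner~\cite{TW98}, and coupling such families with different drifts recalls the Brownian net of Sun and Swart~\cite{SS08}; we use no result from that literature. We do not claim that the exponent in Theorem~\ref{th:main} is optimal.

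\section{Preliminaries}\label{se:preliminaries}

All graphs are simple. We pass from twists to pages with the following result.

\begin{theorem}[Davies~\cite{Davies22}]\label{th:davies}
If every twist of a vertex ordering has size at most $k\geq 2$, then the edges can be partitioned into at most $2k\log_2k+2k\log_2\log_2k+10k$ pages for that ordering.
\end{theorem}

An \emph{$st$-plane graph} is an $st$-planar graph embedded with $s$ and $t$ on the outer face. Each internal face is bounded by two directed paths, its \emph{left} and \emph{right boundaries}, which run from the \emph{source} to the \emph{sink} of the face. Likewise, the graph has a left and a right boundary from $s$ to $t$. We rely on two standard facts.

\begin{description}
\item[(F1)] Every upward planar graph with at least three vertices is a spanning subgraph of an $st$-plane graph whose faces, including the outer one, are triangles~\cite{DT88,Kelly87}.
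\item[(F2)] Let the \emph{current path} initially be the left boundary of an $st$-plane graph. An internal face is \emph{available} if its left boundary is part of the current path, and \emph{processing} it replaces its left boundary by its right boundary. The dual graph is acyclic~\cite{TT86}. Hence, however the available faces are chosen, the current path remains a directed path from $s$ to $t$, the process stops only when all internal faces have been processed, and every vertex and every edge lies on the current path during exactly one interval of time.
\end{description}

A set of ordered pairs is \emph{independent} if their first elements are distinct and their second elements are distinct.

\stage{Sweeps.} A \emph{sweep} is a sequence of lists $F_0,\dots,F_T$, called \emph{fronts} and read from bottom to top, with $F_0=(s,t)$. We refer to the indices as \emph{times}. \emph{Step} $\tau$ turns $F_{\tau-1}$ into $F_\tau$ in one of two ways.
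\begin{itemize}
\item It inserts a \emph{block}, that is, a non-empty list of new vertices, between two consecutive vertices. These are the \emph{lower} and \emph{upper neighbors} of the block. \emph{Just before} the block means at time $\tau-1$.
\item It deletes a vertex other than $s$ and $t$. The vertex is \emph{dead} from time $\tau$ on.
\end{itemize}
A \emph{gap} of a front is a pair $(x,y)$ of consecutive vertices, its \emph{lower} and \emph{upper ends}. The \emph{positions} of a front are its vertices and its gaps, in their natural order from bottom to top.

An \emph{assignment} $A$ declares every block \emph{low} or \emph{high}. It defines a total order $\prec$ on all vertices of the sweep. Start with $s\prec t$ and add the blocks chronologically, each as a consecutive list. A low block goes immediately after its lower neighbor, and a high block goes immediately before its upper neighbor. That neighbor is the \emph{parent} of the vertices of the block. Dead vertices keep their places. Every front is increasing with respect to $\prec$.

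Reversing all fronts and exchanging low and high reverses $\prec$. This is the symmetry to which we appeal below.

\stage{Curves.} Given an assignment, the \emph{curve} $\gamma_v$ of a vertex $v$ selects a position of every front.
\begin{itemize}
\item If $v$ is on $F_\tau$, then $\gamma_v(\tau)=v$.
\item If $v$ has not been inserted by time $\tau$, then $\gamma_v(\tau)$ is its nearest ancestor that has been. This ancestor is on $F_\tau$, since it is a neighbor of a later block.
\item If $v$ is dead at time $\tau$, then $\gamma_v(\tau)$ is the gap $(x,y)$ of $F_\tau$ with $x\prec v\prec y$.
\end{itemize}
Curves obey two local rules.
\begin{description}
\item[Backward rule.] If the position at time $\tau$ is a vertex $x$, then the position at time $\tau-1$ is the parent of $x$ when $x$ is inserted at step $\tau$, and is $x$ otherwise.
\item[Forward rule.] Suppose that the position at time $\tau-1$ is a gap $g$. If step $\tau$ inserts a block in $g$, then the new position is the gap just above the block when the block is low, and the gap just below it when the block is high. If step $\tau$ deletes an end of $g$, then the new position is the resulting gap. Otherwise it is $g$.
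\end{description}
An \emph{$A$-lineage} on an interval of time is a sequence of vertices, one from each front, that obeys the backward rule. An \emph{$A$-track} is a sequence of gaps that obeys the forward rule. A lineage is determined by its last position and a track by its first. Note that a track cannot pass a vertex while that vertex stays on the front.

A curve, lineage, or track \emph{meets} the block $X$ inserted at step $\tau$ if its position at time $\tau$ is a vertex of $X$, or if its position at time $\tau-1$ is the gap that receives $X$. The curve $\gamma_v$ depends only on the choices made for the blocks that it meets.

Let $u$ and $v$ be vertices. A pair $(x,y)$ \emph{encloses $(u,v)$ at time $\tau$} if $u$ and $v$ lie strictly between $x$ and $y$ in $\prec$, the vertex $v$ is dead at time $\tau$, and $u$ has not yet been inserted. A \emph{$(u,v)$-gap} is a gap of some front $F_\tau$ that encloses $(u,v)$ at time $\tau$.

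\begin{lemma}\label{le:monotone}
Let $u\prec v$.
\begin{enumerate}
\item[(a)] At no time is $\gamma_u$ above $\gamma_v$.
\item[(b)] If a gap $(x,y)$ of $F_\tau$ encloses $(u,v)$ at time $\tau$, then $\gamma_v(\tau)=(x,y)$ and $\gamma_u(\tau)=x$. Moreover, $\gamma_u$ later passes from $x$ to a low block with lower neighbor $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a time $\tau$ and call a vertex \emph{old} if it has appeared by then. Group each other vertex with its nearest old ancestor. Every later block is placed next to its parent, so each group is an interval of $\prec$. At time $\tau$, all vertices of a group have the position of its old vertex. The positions of the old vertices respect $\prec$, because $F_\tau$ is increasing. This proves~(a).

In (b), we have $\gamma_v(\tau)=(x,y)$ by definition. By (a), the vertex $\gamma_u(\tau)$ is neither below $x$ nor above $(x,y)$, so it is $x$. Later $\gamma_u$ passes to a block whose parent is $x$. Since $x\prec u$, part (a) shows that this block is above $x$, so it is low.
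\end{proof}

A sweep \emph{covers} a digraph $G$ if every vertex of $G$ is a vertex of the sweep and every edge $f=(a,b)$ is given a time $\tau(f)$ at which $a$ and $b$ are on the front, with $a$ below $b$ and no vertex of $G$ between them. Every assignment then yields a topological ordering of $G$. We call $f$ a \emph{$(u,v)$-edge} if it encloses $(u,v)$ at time $\tau(f)$.

\begin{lemma}\label{le:twist}
Consider a sweep that covers $G$ and an assignment. Suppose that, for all vertices $u,v$ of $G$, every independent set of $(u,v)$-edges has size at most $k$. Then every twist has size at most $4k+3$.
\end{lemma}

\begin{proof}
In a twist, take an edge $f_0$ with smallest $\tau(f_0)$. Every other edge of the twist has an endpoint of $f_0$ strictly between its own endpoints. Fix an endpoint $v$ of $f_0$, and let $E_v$ consist of the edges of the twist that have $v$ strictly between their endpoints. For $f\in E_v$, the vertex $v$ has appeared by time $\tau(f)$ but is not on the front, so it is dead.

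Take $f_1\in E_v$ with largest $\tau(f_1)$. Every other $f\in E_v$ has an endpoint $u$ of $f_1$ strictly between its endpoints. This vertex is on the front at time $\tau(f_1)\geq\tau(f)$ but not at time $\tau(f)$, so it has not yet been inserted at time $\tau(f)$. Thus $f$ is a $(u,v)$-edge. The edges of a twist are independent, so $|E_v|\leq 2k+1$, and the twist has at most $1+2(2k+1)$ edges.
\end{proof}

\section{Left-non-transitive $st$-plane Graphs}\label{se:non-transitive}

Following~\cite{ABD25}, an $st$-plane graph is \emph{left-non-transitive} if the left boundary of each internal face has at least two edges. The diagram of a planar lattice has this property, as it has no transitive edges at all. For these graphs, the doubling argument familiar from union by size is enough. The later sections do not depend on this one.

\begin{theorem}\label{th:non-transitive}
Every $n$-vertex left-non-transitive $st$-plane graph has a topological ordering in which every twist has size at most $4\log_2n+3$. Hence, its page number is $O(\log n\log\log n)$.
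\end{theorem}

\begin{proof}
We build a sweep and an assignment together.

\stage{Construction:} First insert the inner vertices of the left boundary of the graph, if there are any, as a low block. Then process the faces as in (F2). For each face, delete the inner vertices of its left boundary and then insert the inner vertices of its right boundary, if there are any, as one block. For an edge $f$, let $\tau(f)$ be a time at which $f$ is a gap and no face is partly processed.

The \emph{weight} of a gap is the number of dead vertices between its ends in $\prec$. Before processing a face, compare the weights of the first and the last edge of its left boundary. Make its block low if the first edge is not heavier than the last, and high otherwise. A dead vertex \emph{loses} at this face if the block is low and its position was the first edge, or if the block is high and its position was the last edge.

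\stage{Correctness:} After a face is processed, all dead vertices between its source and its sink have the same position. Hence, the weight of the position of a dead vertex $v$ never decreases. The first and the last edge of a left boundary are distinct, so this weight at least doubles whenever $v$ loses. Thus $v$ loses at most $\log_2n$ times.

Let $f=(a,b)$ be a $(u,v)$-edge, say with $u\prec v$. By Lemma~\ref{le:monotone}(b), a low block with lower neighbor $a$ is inserted after time $\tau(f)$. Until the first such block is inserted, the lower end of $\gamma_v$ remains $a$. So $v$ loses at the face of this block, whose source is $a$. Independent $(u,v)$-edges therefore give distinct losses. The case $v\prec u$ is symmetric, with sinks in place of sources. Now apply Lemma~\ref{le:twist} and Theorem~\ref{th:davies}.
\end{proof}

The same bound holds when the right boundary of each internal face has at least two edges, by mirroring the embedding.

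\section{Normal Sweeps}\label{se:normal}

The argument above fails at a face whose left boundary is a single edge, since then either choice makes the same vertices lose. We will make such choices at random. For the analysis, we need the two neighbors of a block not to compete for later blocks.

A sweep is \emph{normal} if the following holds for every block, with lower neighbor $x$ and upper neighbor $y$: no later block has lower neighbor $x$, or no later block has upper neighbor $y$.

\begin{lemma}\label{le:normal}
Let $G$ be an $n$-vertex $st$-plane graph whose faces are triangles. Then $G$ is covered by a normal sweep, with at most $4n$ vertices and at most $4n$ steps, that has the following property. For every assignment and all vertices $u,v$ of $G$, if every independent set of $(u,v)$-gaps has size at most $\kappa$, then every independent set of $(u,v)$-edges has size at most $2\kappa+1$.
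\end{lemma}

\begin{proof}
After mirroring if necessary, the left boundary of $G$ is the edge $(s,t)$.

\stage{Construction:} We process the faces depth-first, by calling $\textsc{Visit}(s,t)$. For two vertices $p,q$ of the current path, $\textsc{Visit}(p,q)$ runs as long as some available face has its left boundary within the subpath from $p$ to $q$. It picks such a face, with source $a$, sink $c$, and third vertex $b$, and processes it as follows.
\begin{itemize}
\item If the left boundary is the path $(a,b,c)$, it deletes $b$ from the front.
\item If the left boundary is the edge $(a,c)$, it creates two dummy vertices, a \emph{lower proxy} $a'$ of $a$ and an \emph{upper proxy} $c'$ of $c$. It inserts the block $(a',b,c')$ above $a$ and all lower proxies of $a$, and below $c$ and all upper proxies of $c$. It then calls $\textsc{Visit}(a,c)$, and finally deletes $a'$ and $c'$. The block is \emph{active} from its insertion until this call returns.
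\end{itemize}
There are $n-2$ blocks, which gives the bounds on the size. Let $\tau((s,t))=0$. For every other edge $f$, let $\tau(f)$ be the time right after the insertion or deletion that brings $f$ onto the current path. The following properties hold.
\begin{description}
\item[(N1)] The vertices of $G$ on the front form the current path. Between two consecutive ones, $a$ and $c$, the front contains the lower proxies of $a$ from oldest to newest, followed by the upper proxies of $c$ from newest to oldest.
\item[(N2)] While a block is active, its neighbors stay on the front, each adjacent to the corresponding proxy of the block. Every vertex inserted during this period lies between the two proxies.
\item[(N3)] If $f=(a,c)$ is an edge, then at time $\tau(f)$ the front contains no lower proxy of $a$ or no upper proxy of $c$.
\end{description}
The first two follow directly from the procedure. For (N3), observe that the subpaths of the running calls are nested. If one of them started at $a$ and one ended at $c$, then the inner of the two would be the subpath from $a$ to $c$. The edge $(a,c)$ would then have left the current path before time $\tau(f)$, contrary to (F2). By (N1), the sweep covers $G$.

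\stage{Normality:} Consider a block $(a',b,c')$ with neighbors $x$ and $y$. By (N2), no block inserted while it is active has lower neighbor $x$ or upper neighbor $y$. Once $a'$ and $c'$ are deleted, only vertices of $G$ lie between $x$ and $y$, and no available face has its left boundary within the subpath from $a$ to $c$. So this part of the front does not change as long as both $x$ and $y$ are present. If $x$ is deleted first, it is the lower neighbor of no later block. If $y$ is deleted first, it is the upper neighbor of no later block. If neither is deleted, both statements hold.

\stage{From edges to gaps:} Suppose that $u\prec v$; the other case is symmetric. Let $f_i=(a_i,c_i)$ be independent $(u,v)$-edges, let $\tau_i=\tau(f_i)$, and let $g_i=\gamma_v(\tau_i)$. The gap $g_i$ lies between $a_i$ and $c_i$. By (N1), there are three cases for its lower end.

\begin{itemize}
\item \emph{The lower end of $g_i$ is $a_i$.} Then $g_i$ is a $(u,v)$-gap. Its upper end is $c_i$, an upper proxy of $c_i$, or a lower proxy of $a_i$. So these gaps are independent, and this case occurs at most $\kappa$ times.

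\item \emph{The lower end of $g_i$ is an upper proxy of $c_i$.} Let $X_i$ be the active block of this proxy, with neighbors $x_i$ and $y_i$. By (N2), the upper end of $g_i$ is $y_i$, which is $c_i$ or an upper proxy of $c_i$. Since $v$ does not lie between the proxies of $X_i$, it was inserted before $X_i$. Since $x_i\prec v\prec y_i$, it was dead just before $X_i$. By (N3), the lower proxy of $X_i$ is not a proxy of $a_i$, so $x_i\prec a_i\prec u$. Thus $(x_i,y_i)$ encloses $(u,v)$ just before $X_i$ and is a $(u,v)$-gap.

The vertices $y_i$ are distinct. Suppose that $x_i=x_j$, with $X_i$ earlier than $X_j$. By (N2), $X_j$ is inserted after time $\tau_i$. By Lemma~\ref{le:monotone}(b), $\gamma_u$ is at $x_i$ just before $X_j$, and so also at time $\tau_i$, when $x_i$ has already appeared. This contradicts Lemma~\ref{le:monotone}(a), as $x_i\prec a_i\prec u$. Hence, the gaps $(x_i,y_i)$ are independent, and this case occurs at most $\kappa$ times.

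\item \emph{The lower end of $g_i$ is a lower proxy $a'$ of $a_i$.} By (N3), the upper proxy in the block of $a'$ is above $c_i$, so $v$ lies between the two proxies of this block. Blocks are placed consecutively, so $v$ was inserted no earlier than $a'$. Let $\sigma\leq\tau_i$ be the time at which $v$ is inserted. Since $a_i\prec u\prec v$, the vertex $\gamma_u(\tau_i)$ is $a_i$ or a lower proxy of $a_i$ that is not newer than $a'$. It has appeared by time $\sigma$, so it equals $\gamma_u(\sigma)$. Thus $\gamma_u(\sigma)$ determines $a_i$, and this case occurs at most once.\qedhere
\end{itemize}
\end{proof}

By Lemmas~\ref{le:twist} and~\ref{le:normal}, it remains to prove the following statement, which no longer mentions graphs.

\begin{theorem}\label{th:sweep}
Every normal sweep with at most $N$ vertices and at most $N$ steps has an assignment such that, for all vertices $u$ and $v$, every independent set of $(u,v)$-gaps has size $O(\log^4N)$.
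\end{theorem}

We fix such a sweep for the next two sections.

\section{Random Assignments}\label{se:random}

We give every vertex $x$ two, possibly empty, \emph{classes} of blocks, $\Out(x)$ and $\In(x)$. A block with lower neighbor $x$ and upper neighbor $y$ belongs to $\Out(x)$ if some later block has lower neighbor $x$, and to $\In(y)$ otherwise. Normality gives the following symmetric property, which is all that we use about classes.

\begin{description}
\item[(C)] Every block belongs to exactly one class, which is the $\Out$-class of its lower neighbor or the $\In$-class of its upper neighbor. Among the blocks with lower neighbor $x$, only the last can be outside $\Out(x)$. Among the blocks with upper neighbor $y$, only the last can be outside $\In(y)$.
\end{description}

Let $K$ be a positive integer, and give each class an independent uniformly random \emph{value} in $\{1,\dots,K\}$. For $\theta=0,\dots,K$, let $A_\theta$ be the assignment in which a block is high exactly when the value of its class is at most $\theta$. A block that is high in $A_\theta$ is high in $A_{\theta'}$ for all $\theta'>\theta$.

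\begin{observation}\label{ob:hug}
Let $Y$ and $Y'$ be blocks with upper neighbor $y$, with $Y$ earlier than $Y'$. If the blocks of $\In(y)$ are low in $A_\theta$ and an $A_\theta$-track meets $Y$, then its upper end is $y$ from just before $Y$ until just before $Y'$.
\end{observation}

Indeed, $y$ stays on the front during this period. By (C), each block with upper neighbor $y$ that is earlier than $Y'$ is low, so the track passes above it.

Let $P$ be a lineage and $L$ a track on the same interval, possibly for different assignments, with $P$ below $L$ at all times. A vertex $x$ is \emph{rising} if, within the interval, $P$ passes from $x$ to a block with lower neighbor $x$. We denote this block by $X_x$. A \emph{touch} is a gap $L(\tau)$ whose lower end is $P(\tau)$ and is rising. If $P$ is above $L$ at all times, touches are defined symmetrically. Set
\[
r=\left\lceil K^2\ln\bigl(4(K+1)^2(N+1)^4\bigr)\right\rceil .
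\]

\begin{lemma}\label{le:touch}
With probability at least $1/2$, the following holds for all $\theta\neq\theta'$. If an $A_\theta$-lineage and an $A_{\theta'}$-track are defined on the same interval and one stays below the other, then they have fewer than $4r$ independent touches.
\end{lemma}

\begin{proof}
Fix $\theta$, $\theta'$, the interval, the last position of the lineage $P$, and the first position of the track $L$. We show that, with probability at most $(1-K^{-2})^r$, the lineage stays below the track and they have $4r$ independent touches. The opposite side is symmetric, with each value $i$ replaced by $K+1-i$. There are at most $2(K+1)^2(N+1)^4$ cases in total, so the lemma follows by a union bound.

Let $\theta_1<\theta_2$ be the two numbers $\theta,\theta'$. Condition on the set of classes with value at most $\theta_1$; this determines $A_{\theta_1}$. Call a class \emph{good} if its value is at most $\theta_2$, and \emph{bad} otherwise. Under the conditioning, the classes are good independently, each with probability at least $1/K$. Blocks of good classes are high in $A_{\theta_2}$. Blocks of bad classes are low in both assignments.

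\stage{Case 1: $P$ follows $A_{\theta_1}$ and $L$ follows $A_{\theta_2}$.} Then $P$ is fixed. We follow $L$ forward in time and examine the class of every block that it meets. Suppose that $L$ meets a block $Y$ whose class $Z$ has not been examined. This is a \emph{trial} if there is a rising vertex $x$ such that $Y$ is not later than $X_x$ and either $Z=\Out(x)$, or $Z$ is an $\In$-class that contains $X_x$.

We claim that, if $L$ stays above $P$, then no two consecutive trials both find a good class.
\begin{itemize}
\item Suppose that a trial finds that $Z=\In(y)$ is good. The vertex $y$ is the upper neighbor of both $Y$ and $X_x$, so $L$ is still below $y$ just before $X_x$. At that time $P$ is at $x$, so $L$ is in the gap $(x,y)$. It then passes below $X_x$, and hence below $P$. So this cannot happen.
\item Suppose that a trial finds that $Z=\Out(x)$ is good. By (C), $L$ keeps the lower end $x$ and meets only blocks of $Z$ until it meets $X_x$. As $L$ stays above $P$, the class of $X_x$ is bad. Thus $X_x\neq Y$, and the class of $X_x$ is $\In(y)$ for its upper neighbor $y$. If $L$ had met a block of $\In(y)$ before $Y$, then $Y$ would have upper neighbor $y$ by Observation~\ref{ob:hug}, and would belong to $\In(y)$ by (C). So $\In(y)$ has not been examined, and meeting $X_x$ is the next trial. It finds a bad class.
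\end{itemize}
Given everything examined earlier, each trial finds a good class with probability at least $1/K$. Grouping the trials into consecutive pairs, we see that the probability that $L$ stays above $P$ and there are at least $2r$ trials is at most $(1-K^{-2})^r$.

It remains to show that, if $L$ stays above $P$, then there are at most two independent touches per trial. Consider a touch at time $\tau$, with lower end $x$. From then on, $L$ keeps the lower end $x$ until it meets a block $Y$ of a bad class $Z$. This happens no later than $X_x$, since otherwise $L$ would pass below $P$. By (C), either $Z=\Out(x)$, or $Y=X_x$ and $Z=\In(y)$ for the upper neighbor $y$ of $X_x$. In both cases, the first meeting of $L$ with a block $Y_0$ of $Z$ is a trial, and we charge the touch to it.

All touches charged to $\Out(x)$ have lower end $x$. Consider a touch charged to $\In(y)$. If it occurs before $Y_0$ is inserted, then its lower end is the lower neighbor of $Y_0$. Otherwise its upper end is $y$, by Observation~\ref{ob:hug}. So at most two independent touches are charged to each trial.

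\stage{Case 2: $L$ follows $A_{\theta_1}$ and $P$ follows $A_{\theta_2}$.} Then $L$ is fixed. Call a block \emph{marked} if its lower neighbor is the lower end of $L$ at some time before the block is inserted. We follow $P$ backward in time and examine the class of every block that it meets. Suppose that $P$ meets a block $Y$ whose class $Z$ has not been examined. This is a \emph{trial} if $Z$ contains a marked block that is not later than $Y$. Let $Y'$ be the latest such block, and let $x$ be its lower neighbor.

If $Z$ is an $\In$-class, then the trial also examines $\Out(x)$. This class has not been examined before, for two reasons. First, $Y'$ is the last block with lower neighbor $x$ by (C), so all blocks of $\Out(x)$ are earlier than $Y$ and have not been met. Second, $Z$ is the only $\In$-class containing a block with lower neighbor $x$, so no other trial has examined $\Out(x)$ in advance. The trial \emph{succeeds} if the one or two classes that it examines are good. Given everything examined earlier, this has probability at least $K^{-2}$.

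We claim that, if a trial succeeds, then $P$ does not stay below $L$. First, $P$ is above $x$ just before $Y'$. Indeed, if $Z=\Out(x)$, then $Y'=Y$ and $P$ is at the upper neighbor of $Y$. If $Z=\In(y)$, then $P$ moves from $Y$ back to $y$, and is still there just before $Y'$. Going back in time while $x$ is on the front, $P$ can cease to be above $x$ only through a low block with lower neighbor $x$. But all such blocks earlier than $Y'$ belong to the good class $\Out(x)$. So $P$ is above $x$, and hence above $L$, at a time at which $x$ is the lower end of $L$. Therefore, the probability that $P$ stays below $L$ and there are at least $r$ trials is at most $(1-K^{-2})^r$.

It remains to show that, if $P$ stays below $L$, then there are at most three independent touches per trial. For a touch with lower end $x$, the block $X_x$ is marked, is met by $P$, and belongs to a bad class. This class is therefore examined in some trial, and we charge the touch to it. All touches charged to $\Out(x)$ have lower end $x$.

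Among the lower ends of the touches charged to $\In(y)$, let $x_1$ be the one that $P$ visits first in forward time. Consider such a touch, at time $\tau$, with lower end $x\neq x_1$. Then $X_{x_1}$ has been inserted by time $\tau$ and $X_x$ has not, so $y$ is on the front from just before $X_{x_1}$ until time $\tau$. At time $\tau$, the track is below $y$. Hence, it is also below $y$ just before $X_{x_1}$, when it is above $x_1$. So $L$ meets $X_{x_1}$, and by Observation~\ref{ob:hug} the touch has upper end $y$. Thus at most two independent touches are charged to an $\In$-class, and at most one to an $\Out$-class. A trial examines at most one class of each kind, which completes the proof.
\end{proof}

\section{Combining the Assignments}\label{se:combining}

Lemma~\ref{le:touch} says nothing about a lineage and a track of the same assignment. We now construct one assignment $A$ whose curves locally follow the assignments $A_\theta$, in such a way that a lineage and a track that touch follow different ones. Set
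\[
D=3(\lfloor\log_2N\rfloor+1)\qquad\text{and}\qquad K=16D+8,
\]
and fix values of the classes for which the conclusion of Lemma~\ref{le:touch} holds. Note that $r=O(\log^3N)$.

\subsection{Pivots and Labels}

We grow a partial assignment and a set of vertices called \emph{pivots}. All blocks met by the curve of a pivot are assigned, so this curve is the same in every completion of the partial assignment. Each pivot $p$ also receives a \emph{label} $\lambda_p(\tau)\in\{0,\dots,K\}$ for every time $\tau$.

The set of vertices that precede a pivot $p$ does not depend on the completion. Indeed, every vertex $w\neq p$ is on the front at some time at which $\gamma_p$ is not at $w$. (If $w$ is an ancestor of $p$, take the time at which $\gamma_p$ passes to a child of $w$.) Lemma~\ref{le:monotone}(a) then decides whether $w\prec p$. Thus two consecutive pivots $p\prec q$ define a \emph{region} $(p,q)$, which contains the vertices strictly between them. We call $p$ and $q$ its \emph{boundaries}.

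Initially, no block is assigned and the pivots are $s$ and $t$, with constant labels $\lambda_s=8D+8$ and $\lambda_t=8D$. The region $(s,t)$ has \emph{depth} $0$. As long as some region $(p,q)$, of depth $d$ say, is non-empty, we split it as follows.

\begin{enumerate}
\item For every time $\tau$, define
\[
\theta(\tau)=
\begin{cases}
\min\{\lambda_p(\tau),\lambda_q(\tau)\}-8 & \text{if $\gamma_p(\tau)$ is a vertex and $\gamma_q(\tau)$ is a gap,}\\
\max\{\lambda_p(\tau),\lambda_q(\tau)\}+8 & \text{if $\gamma_p(\tau)$ is a gap and $\gamma_q(\tau)$ is a vertex,}\\
\lfloor(\lambda_p(\tau)+\lambda_q(\tau))/2\rfloor & \text{otherwise.}
\end{cases}
\]
\item Complete the assignment temporarily. An unassigned block inserted at step $\tau$ gets the choice that it has in $A_{\theta(\tau)}$.
\item Choose a vertex $v$ of the region, called \emph{the pivot of the region}.
\begin{itemize}
\item If $d\equiv0\pmod 3$, take a median of the region in the order given by the temporary assignment.
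\item If $d\equiv1\pmod 3$, take a vertex that is deleted first.
\item If $d\equiv2\pmod 3$, take a vertex that is deleted last.
\end{itemize}
Vertices that are never deleted count as deleted at time $\infty$.
\item Keep the temporary choices for the blocks met by $\gamma_v$, and discard the other temporary choices.
\item Set $\lambda_v(\tau)=\lambda_p(\tau)$ if $\gamma_v(\tau)=\gamma_p(\tau)$. Otherwise, set $\lambda_v(\tau)=\lambda_q(\tau)$ if $\gamma_v(\tau)=\gamma_q(\tau)$. At all remaining times, set $\lambda_v(\tau)=\theta(\tau)$.
\end{enumerate}
The two \emph{children} $(p,v)$ and $(v,q)$ of the region have depth $d+1$.

Region sizes at least halve every three levels, so every non-empty region has depth less than $D$. Each level widens the range of the labels by at most $8$ on either side, so all labels and all numbers $\theta(\tau)$ lie in $\{0,\dots,K\}$. In the end every vertex is a pivot. Every block is met by the curves of its own vertices, so we obtain an assignment $A$. From now on, $\prec$ and all curves refer to $A$.

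\subsection{Properties of the Labels}

The \emph{type} of a vertex at time $\tau$ records whether its position is a vertex or a gap, that is, whether it is dead. The second and third rules for choosing a pivot serve to prove the next lemma.

\begin{lemma}\label{le:sign}
Let $v$ be the pivot of the region $(p,q)$, and consider a time at which $\gamma_v$ differs from both $\gamma_p$ and $\gamma_q$. At this time, the following hold.
\begin{enumerate}
\item[(a)] Suppose that $\gamma_v$ is a vertex. If $\gamma_p$ is a gap, then $\lambda_v>\lambda_p$. If $\gamma_q$ is a gap, then $\lambda_v<\lambda_q$.
\item[(b)] Suppose that $\gamma_v$ is a gap. If $\gamma_p$ is a vertex, then $\lambda_v<\lambda_p$. If $\gamma_q$ is a vertex, then $\lambda_v>\lambda_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
All positions, types, and labels refer to the given time, at which $\lambda_v=\theta$. If $p$ and $q$ have different types, the claims follow from the definition of $\theta$. If $p$, $q$, and $v$ have the same type, there is nothing to prove. So assume that $p$ and $q$ have the same type and that $v$ has the other one.

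For a region $(p',q')$ whose boundaries have the same type, define its \emph{slack} as $\lambda_{q'}-\lambda_{p'}$ if their positions are gaps, and as $\lambda_{p'}-\lambda_{q'}$ if their positions are vertices. It suffices to show that $(p,q)$ has slack at least $2$, since then $\theta$ lies strictly between $\lambda_p$ and $\lambda_q$ and all inequalities have the required direction.

Let $R_1,\dots,R_j=(p,q)$ be the longest sequence of regions, each a child of the previous one, whose boundaries all have the type of $p$. Each of them contains $v$ and has its boundaries at distinct positions. For $i<j$, the pivot of $R_i$ is a boundary of $R_{i+1}$, so its type differs from that of $v$. However, if $v$ is dead, then so is a first-deleted vertex of $R_i$, and if $v$ is not dead, then neither is a last-deleted vertex of $R_i$. So one of the three rules for choosing a pivot is not used for any of $R_1,\dots,R_{j-1}$. The rules alternate cyclically, hence $j\leq3$.

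The slack of $R_1$ is at least $8$. This is clear if $R_1=(s,t)$. Otherwise, $R_1$ is a child of a region whose boundaries have different types. The pivot of that region is at a position different from both of them, and so its label is given by one of the first two lines in the definition of $\theta$. If these boundaries are a vertex below a gap, the new label is at least $8$ smaller than both of their labels. If they are a gap below a vertex, it is at least $8$ larger than both. In each case, the child whose boundaries have equal types has slack at least $8$.

Finally, $R_{i+1}$ has the same slack as $R_i$ if the pivot of $R_i$ shares its position with the boundary that it replaces. Otherwise, $R_{i+1}$ has at least half the slack of $R_i$, rounded down. So the slack of $R_j$ is at least $8/4=2$.
\end{proof}

\begin{lemma}\label{le:adjacent}
At any time, two vertices with the same position have the same label. If the position of one is an end of the position of the other, then they have different labels.
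\end{lemma}

\begin{proof}
Fix the time and add the pivots in the order of their selection. Suppose that the pivot $v$ of a region $(p,q)$ has the same position as an earlier pivot. By Lemma~\ref{le:monotone}(a), it has the same position as $p$ or $q$, and it inherits the label. This proves the first statement by induction, so labels can be attached to positions.

Now consider a gap and one of its ends, both occupied by curves. Let $v$ be the first pivot to occupy the one that is occupied later. No position lies between the two, so by Lemma~\ref{le:monotone}(a) a boundary of the region of $v$ is at the other one. The two labels differ by Lemma~\ref{le:sign}.
\end{proof}

\begin{lemma}\label{le:quiet}
For every vertex $v$, all but at most $3D+2$ steps $\tau$ have the following two properties. First, $\lambda_v(\tau-1)=\lambda_v(\tau)$. Second, if $\gamma_v$ meets a block at step $\tau$, then this block has the same choice in $A$ as in $A_{\lambda_v(\tau)}$.
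\end{lemma}

\begin{proof}
Let $S(v)$ consist of $s$, $t$, and the pivots of all regions that contain $v$. Then $v\in S(v)$ and $|S(v)|\leq D+2$. If $v$ is the pivot of $(p,q)$, then $S(p)$ and $S(q)$ are subsets of $S(v)$. The \emph{pattern} of $v$ at a given time records the types of the members of $S(v)$, and which of them have equal positions. A step is \emph{quiet} for $v$ if it does not change this pattern. Such a step is also quiet for $p$ and $q$.

\stage{Almost all steps are quiet:} There are at most $D$ changes of type. By Lemma~\ref{le:monotone}(a), the equalities between positions are determined by the at most $D+1$ pairs of members of $S(v)$ that are consecutive in $\prec$. If two curves are at the same vertex at some time, then they agree at all earlier times, by the backward rule. If they are at the same gap, then they agree at all later times, by the forward rule. So each pair causes at most two changes, and at most $3D+2$ steps are not quiet.

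\stage{Quiet steps have both properties:} By induction on the depth, the label of $v$ at a given time is determined by its pattern at that time. This gives the first property. We prove the second by induction on the order in which the pivots are selected. The curves of $s$ and $t$ meet no block. So let $v$ be the pivot of $(p,q)$, and let $\gamma_v$ meet a block $X$ at a quiet step $\tau$.

If $\gamma_v$ agrees with $\gamma_p$ at times $\tau-1$ and $\tau$, then $\gamma_p$ meets $X$ and $\lambda_v(\tau)=\lambda_p(\tau)$, so induction applies. The same holds for $q$. We may therefore assume that $\gamma_v$ is strictly between $\gamma_p$ and $\gamma_q$ at both times, and thus $\lambda_v(\tau)=\theta(\tau)$. If $X$ was unassigned when the region was split, we are done by construction.

Otherwise, $X$ is met by the curve of an earlier pivot $z$, with $z\preceq p$ or $q\preceq z$. Suppose that $z\preceq p$. Let $(x,y)$ be the gap that receives $X$. At time $\tau-1$, every curve that meets $X$ is either in this gap or at the parent of the vertices of $X$. Hence, $\gamma_z(\tau-1)$ and $\gamma_v(\tau-1)$ are these two adjacent positions, and $\gamma_p(\tau-1)=\gamma_z(\tau-1)$. There are two possibilities.
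\begin{itemize}
\item We have $\gamma_p(\tau-1)=(x,y)$ and $\gamma_v(\tau-1)=y$. Then $X$ is high in $A$, and $\gamma_p$ meets $X$. By induction, $X$ is high in $A_{\lambda_p(\tau)}$. Lemma~\ref{le:sign}(a) gives $\lambda_v(\tau)>\lambda_p(\tau)$, so $X$ is high in $A_{\lambda_v(\tau)}$.
\item We have $\gamma_p(\tau-1)=x$ and $\gamma_v(\tau-1)=(x,y)$. Then $X$ is low in $A$. The position $\gamma_p(\tau)$ is a vertex, because the step is quiet. It is not below $\gamma_z(\tau)\in X$, and it is below $\gamma_v(\tau)$, which is the gap just above $X$. So $\gamma_p$ meets $X$, and by induction $X$ is low in $A_{\lambda_p(\tau)}$. Lemma~\ref{le:sign}(b) gives $\lambda_v(\tau)<\lambda_p(\tau)$, so $X$ is low in $A_{\lambda_v(\tau)}$.
\end{itemize}
If $q\preceq z$, the same argument shows that $\gamma_q$ meets $X$. Either $\gamma_q$ is at a gap, $X$ is low, and $\lambda_v(\tau)<\lambda_q(\tau)$; or $\gamma_q$ is at a vertex, $X$ is high, and $\lambda_v(\tau)>\lambda_q(\tau)$. The conclusion follows in the same way.
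\end{proof}

\subsection{Bounding the Twists}

\begin{proof}[Proof of Theorem~\ref{th:sweep}]
Use the assignment $A$, and let $u\prec v$; the case $v\prec u$ is symmetric. All $(u,v)$-gaps occur between the deletion of $v$ and the insertion of $u$. On this interval, $\gamma_u$ is an $A$-lineage and $\gamma_v$ is an $A$-track that stays above it.

Cut the interval at the steps that are exceptional in Lemma~\ref{le:quiet} for $u$ or for $v$. This gives at most $6D+5$ subintervals. On each of them, $\lambda_u$ and $\lambda_v$ are constant, $\gamma_u$ is an $A_{\lambda_u}$-lineage, and $\gamma_v$ is an $A_{\lambda_v}$-track.

Consider a subinterval in which a $(u,v)$-gap occurs. By Lemmas~\ref{le:monotone}(b) and~\ref{le:adjacent}, we have $\lambda_u\neq\lambda_v$ there. Again by Lemma~\ref{le:monotone}(b), every $(u,v)$-gap of the subinterval is a touch of this lineage and this track, unless its lower end is the last position of $\gamma_u$ in the subinterval. By Lemma~\ref{le:touch}, the subinterval contributes at most $4r$ independent $(u,v)$-gaps. The total is at most $4r(6D+5)=O(\log^4N)$.
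\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By (F1), we may assume that the graph is an $st$-plane graph whose faces are triangles. Apply Theorem~\ref{th:sweep}, with $N=4n$, to the sweep of Lemma~\ref{le:normal}. By Lemmas~\ref{le:normal} and~\ref{le:twist}, the resulting topological ordering has no twist larger than
\[
4\bigl(2\cdot4r(6D+5)+1\bigr)+3=O(\log^4n).
\]
Theorem~\ref{th:davies} gives the bound on the page number.

For the algorithmic claim, assume as usual that an upward planar embedding is given. The triangulation, the sweep, and the assignment $A$ are computed in polynomial time once the values of the classes have been drawn. A largest twist of an ordering can also be found in polynomial time, as a maximum clique of a circle graph~\cite{Gavril73}. We draw new values until the bound above is met. By Lemma~\ref{le:touch}, the expected number of rounds is at most two. Thus the ordering is computed from the embedding in expected polynomial time.
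\end{proof}

\section{Conclusions and Open Problems}\label{se:conclusions}

We have lowered the upper bound on the page number of upward planar graphs, and hence of planar posets, from $O(n^{2/3}\log^{2/3}n)$ to $O(\log^4n\log\log n)$. The ordering that achieves it is a mixture of the two orders of a dominance drawing.

The main remaining problem is to determine the exact order of growth. Our four logarithmic factors have three sources. One comes from the union bound in Lemma~\ref{le:touch}, two from the success probability $K^{-2}$ in its proof, and one from the number of times a curve changes its label. Theorem~\ref{th:non-transitive} shows that a single factor suffices for left-non-transitive graphs. Does every upward planar graph have a topological ordering whose twists have size $O(\log n)$?

Two further questions seem worth studying. Can an ordering with polylogarithmic twists be found deterministically in polynomial time? And can the bound of Theorem~\ref{th:non-transitive} be lowered to a constant for planar lattices?

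\end{document}
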